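\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\len}{len}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\K}{\mathbb K}
\newcommand{\T}{\mathbb T}
\newcommand{\OO}{\mathcal O}
\newcommand{\A}{\mathcal A}
\newcommand{\G}{\mathcal G}
\newcommand{\M}{\mathcal M}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fS}{\mathfrak S}

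\begin{document}

\title[Zaremba's conjecture for almost all Gaussian integers]{Zaremba's conjecture for almost all Gaussian integers and thin semigroups in Bianchi groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, outside an exceptional set with a power saving, every Gaussian integer is the denominator of a continued fraction whose partial quotients lie in $\N+i\Z$ and have modulus at most $50$. This is the density one form of a conjecture of Sarkar. Outside such a set we also give an asymptotic formula for the number of these continued fractions with a given denominator. More generally, let $\OO$ be the ring of integers of any imaginary quadratic field. For every subsemigroup of $\SL_2(\OO)$ with critical exponent greater than $3/2$, almost every locally admissible element of $\OO$ is a matrix entry. The main ingredient is a minor arc estimate which combines a projection argument with a non-divergence estimate for congruence lattices.
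\end{abstract}

\maketitle

\section{Introduction}
We study which integers of an imaginary quadratic field occur as entries of a thin semigroup. There are two settings: continued fractions over $\Z[i]$, where we obtain an asymptotic formula, and arbitrary subsemigroups of Bianchi groups, where we obtain a local--global theorem.

We begin with continued fractions. Let $\N=\{1,2,\dotsc\}$, let $\A\subset\N+i\Z$ be finite, and put $g_a=\left(\begin{smallmatrix}0&1\\1&a\end{smallmatrix}\right)$. If $(b,n)$ is the right column of $g_{a_1}\dotsm g_{a_k}$, then $b$ and $n$ are coprime and
\[
\frac bn=[a_1,\dotsc,a_k]=\cfrac1{a_1+\cfrac1{\ddots+\cfrac1{a_k}}}.
\]
Let $r_\A(n)$ be the number of finite words in $\A$ with denominator $n$. Let $\delta$ be the Hausdorff dimension of the set of infinite continued fractions with partial quotients in $\A$.

\begin{theorem}\label{thm:CF}
Suppose that $\delta>3/2$ and that $\A-\A$ generates the additive group $\Z[i]$. There exist $c,\eta>0$ such that
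\[
\sum_{0<|n|\le R}\Bigl|r_\A(n)-c\,\fS(n)|n|^{2\delta-2}\Bigr|^2\ll R^{4\delta-2-\eta},
\]
where $\fS(n)=\zeta_{\mathbb Q(i)}(2)\prod_{\fp\mid n}(1-N\fp^{-1})$.
\end{theorem}

\begin{corollary}\label{cor:CF}
The hypotheses of Theorem \ref{thm:CF} hold for $\A=\{a\in\N+i\Z:|a|\le50\}$. Under these hypotheses there exists $\eta>0$ with the following properties.
\begin{enumerate}
\item All but $O(R^{2-\eta})$ Gaussian integers $n$ with $|n|\le R$ are denominators of continued fractions with partial quotients in $\A$, and satisfy
\[
r_\A(n)=(1+O(R^{-\eta}))\,c\,\fS(n)|n|^{2\delta-2}.
\]
\item The number of words whose denominator is a Gaussian prime of modulus at most $R$ is asymptotic to $2c\,\zeta_{\mathbb Q(i)}(2)R^{2\delta}/(\delta\log R)$.
\end{enumerate}
\end{corollary}

For the second setting, let $\K$ be any imaginary quadratic field, with ring of integers $\OO$. A vector in $\OO^2$ is \emph{unimodular} if its coordinates generate the unit ideal. We write $u\cdot w=u_1w_1+u_2w_2$. The critical exponent of a subsemigroup $\Gamma\subset\SL_2(\OO)$ is
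\[
\delta_\Gamma=\limsup_{R\to\infty}\frac{\log\#\{\gamma\in\Gamma:\|\gamma\|\le R\}}{2\log R}\le2.
\]
Given unimodular $u,w$, call $n\in\OO$ \emph{admissible} if it is congruent to an element of $u\cdot\Gamma w$ modulo every positive integer.

\begin{theorem}\label{thm:general}
Let $\Gamma\subset\SL_2(\OO)$ be any subsemigroup with $\delta_\Gamma>3/2$, and let $u,w$ be unimodular. The admissible integers form a nonempty union of residue classes to some modulus, and
\[
\#\{n\in\OO:\ |n|\le R,\ n\text{ is admissible},\ n\notin u\cdot\Gamma w\}=o(R^2).
\]
\end{theorem}

In particular this applies to subgroups, with no assumption of finite generation, geometric finiteness or existence of cusps. Its proof also gives a form of Zaremba's conjecture that makes sense when $\OO$ is not Euclidean.

\begin{corollary}\label{cor:allfields}
For every imaginary quadratic field there exists $c_\K>0$ such that all $n\in\OO$ outside a set of density zero have the following property. There is $b\in\OO$ coprime to $n$ with $|b/n-x/y|\ge c_\K|y|^{-2}$ for all $x,y\in\OO$ such that $y\ne0$ and $x/y\ne b/n$.
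\end{corollary}

\begin{remark}
The exceptional set in Theorem \ref{thm:general} can be infinite, even for subgroups of finite index. By Kubota \cite{Kub}, the quadratic residue symbol of the bottom row is a character of a suitable principal congruence subgroup of $\SL_2(\Z[i])$, say of level $m$, and its kernel $\Gamma$ is not a congruence subgroup. Take $u=e_2$ and $w=\gamma_0e_2$, where $\gamma_0$ has symbol $-1$. Every $n\equiv1\bmod m$ is admissible, but no square is represented. This is the reciprocity obstruction found for semigroups in $\SL_2(\Z)$ by Rickards--Stange \cite{RS}.
\end{remark}

We now describe the background. Zaremba \cite{Zar} conjectured that every positive integer is the denominator of a fraction with absolutely bounded partial quotients. Bourgain--Kontorovich \cite{BK} proved this for a set of density one, using alphabets of dimension above about $0.984$. The threshold was lowered to $5/6$ by Frolenkov--Kan \cite{FK} and Huang \cite{Hua}. Kan obtained a positive proportion above $0.7807\dotso$ in \cite{Kan16} and above $0.7748\dotso$ in \cite{Kan21}. The congruence counting theorem of Magee--Oh--Winter \cite{MOW} gives a power saving in the exceptional set. The recent preprints of Shkredov \cite{Shk} and Zhang \cite{Zha} treat all positive integers, by a different method and with a very large alphabet. We do not use them.

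Sarkar \cite{Sar} extended the counting theorem of \cite{MOW} to $\SL_2(\Z[i])$, with the following problem in view. Denominators are understood here up to units.

\begin{conjecture}[{\cite[Conjecture 1.5]{Sar}}]\label{conj}
For some finite $\A\subset\N+i\Z$, every element of $\N+i\Z$ is the denominator of a continued fraction with partial quotients in $\A$.
\end{conjecture}

We do not prove Conjecture \ref{conj} in full. Corollary \ref{cor:CF} proves it apart from $O(R^{2-\eta})$ exceptions. To our knowledge, not even a positive proportion of denominators was known over any imaginary quadratic field. The closest results are those of Gonz\'alez Robert--Hussain--Shulga \cite{GHS}, on Hurwitz expansions whose denominators are powers of particular Gaussian integers, and of Lee \cite{Lee}, on counts averaged over the denominator.

One difficulty has no counterpart over $\Z$. Even the infinite alphabet $\N+i\Z$ has dimension only about $1.856$ \cite{MU,FN}. Enlarging $\A$ therefore never brings $\delta$ near $2$, and arguments that need almost full dimension, such as those of \cite{BK,Shk}, do not apply. Our threshold is three quarters of the full dimension, a smaller fraction than in any of the works over $\Z$ cited above.

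\subsection{Outline of the proof of Theorem \ref{thm:CF}}
We use the circle method on $\C/\OO$ and exploit the factorization of words, as in \cite{BK}.

Cutting a word in two writes its denominator as $x\cdot v$. We regard this as the projection of the set of vectors $x$ in a variable direction $v$, in the spirit of Kaufman \cite{Kau}. To treat frequencies near rationals with denominators of modulus about $Q$, we must resolve the points $\rho v\in(\C/\OO)^2$, where $\rho$ is such a rational. Their typical spacing is $Q^{-3/2}$, but they can cluster much more tightly. Clustering occurs only when a lattice attached to $v$ and the denominator of $\rho$ has a short vector. A non-divergence estimate, of the kind familiar from random walks on spaces of lattices \cite{EM}, shows that this is rare for \emph{every} denominator. We can then work at the typical spacing, and this gives the threshold $3/2$.

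On the major arcs we need to count modulo all integers, and also to control the argument of the denominator. Neither is provided by \cite{Sar}, so we prove the required bounds for transfer operators directly. At large frequencies, $\delta>1$ allows a bilinear estimate, akin to the volume bound in the fractal uncertainty principle \cite{DZ}, to replace Dolgopyat's method. As in \cite{OW}, unitarity makes the estimate uniform in the modulus. At small frequencies we use quotients of words of equal length, as in \cite{MOW,Sar}. Here they generate $\SL_2(\Z[i])$, so the classical property $(\tau)$ suffices.

\subsection{Organization of the paper}
Section \ref{sec:prelim} sets up a framework common to both settings. Section \ref{sec:transfer} treats transfer operators and congruence counting. Section \ref{sec:lattices} contains the non-divergence estimate and Section \ref{sec:minor} the minor arc bound. We prove Theorem \ref{thm:CF} in Section \ref{sec:convert} and Theorem \ref{thm:general} in Section \ref{sec:general}.

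\section{Preliminaries}\label{sec:prelim}
Let $-\Delta$ be the discriminant of $\K$ and put $e(z)=\exp(4\pi i\operatorname{Im}(z)/\sqrt\Delta)$. The lattice $\OO$ is self-dual for the pairing $e(zz')$. We normalize Lebesgue measure so that $\T=\C/\OO$ has mass $1$. For $x\in\K$ or $x\in\K^2$, the \emph{denominator} $\fq(x)$ is the ideal of those $q\in\OO$ for which $qx$ is integral. Every nonzero element of an ideal $\fq$ has modulus at least $N\fq^{1/2}$, and some nonzero element has modulus $\ll N\fq^{1/2}$.

We use the Euclidean norm on $\C^2$, the operator norm on matrices, and the metric $\angle(x,y)=|\det(x,y)|/(|x||y|)$ on $\mathbb P^1(\C)$. For $z\in\C$ put $\hat z=(z,1)$. For $g=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ put $j(g,z)=cz+d$. Implied constants may depend on $\K$, on the data fixed in this section, and on the constants implied in the hypotheses of a statement.

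\subsection{Ping-pong systems}
\begin{definition}
A \emph{ping-pong system} consists of a finite set $\G\subset\GL_2(\OO)$ of at least two matrices of determinant $\pm1$, and a closed disk $D\subset\C$, with the following properties. Here $\Sigma$ is the monoid generated by $\G$.
\begin{enumerate}
\item The disks $gD$, $g\in\G$, lie in $D$ and have disjoint interiors.
\item $|j(\gamma,z)|\asymp\|\gamma\|$ for all $\gamma\in\Sigma$ and $z\in D$.
\end{enumerate}
\end{definition}

Fix such a system. By (1), $\Sigma$ is free, and we call its elements words. By (2), the cocycle identity for $j$ and discreteness, there is $\kappa\in(0,1)$ with
\begin{equation}\label{eq:mult}
\|\alpha\beta\|\asymp\|\alpha\|\|\beta\|,\qquad \|\gamma\|^{-2}\ll\kappa^{\len\gamma}\qquad(\alpha,\beta,\gamma\in\Sigma).
\end{equation}
Consecutive prefixes of a word have comparable norms. Hence a word of norm $\asymp Z_1\dotsm Z_l$, with all $Z_i\gg1$, is a product of words of norms $\asymp Z_1,\dotsc,Z_l$. Note also that $|\gamma\hat z|\asymp|\gamma^{\mathsf T}e_2|\asymp\|\gamma\|=\|\gamma^{-1}\|$ for $z\in D$.

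For real $\sigma$, consider $\mathcal L_\sigma f(z)=\sum_{g\in\G}|j(g,z)|^{-2\sigma}f(gz)$ on Lipschitz functions on $D$. By the Ruelle--Perron--Frobenius theorem it has a simple leading eigenvalue, with a positive eigenfunction and a spectral gap. This eigenvalue is analytic in $\sigma$, with negative derivative. It equals $1$ at a unique point $\delta$, which is the Hausdorff dimension of the limit set, so $\delta\le2$; see \cite{PP,MU}. Let $h>0$ satisfy $\mathcal L_\delta h=h$. We have
\begin{equation}\label{eq:count}
\sum_{\len\gamma=m}\|\gamma\|^{-2\delta}\asymp1,\qquad \#\{\gamma\in\Sigma:\|\gamma\|\le Z\}\ll Z^{2\delta}.
\end{equation}
The first estimate follows from $\mathcal L_\delta^mh=h$. By extending words to a common length, it gives $\sum\|\gamma\|^{-2\delta}\ll1$ over any prefix-free set. The words with norm in $[Z,2Z]$ form $O(1)$ prefix-free sets, which gives the second estimate.

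\begin{lemma}\label{lem:sep}
Let $z,z'\in D$ and let $L\in\mathbb P^1(\C)$.
\begin{enumerate}
\item If $\gamma=\alpha\beta$, then $\angle(\gamma\hat z,\alpha\hat z')\ll\|\alpha\|^{-2}$ and $\angle(\gamma^{\mathsf T}e_2,\beta^{\mathsf T}e_2)\ll\|\beta\|^{-2}$.
\item Only $O(1)$ words of norm $\asymp Z$ satisfy $\angle(\gamma\hat z,L)\ll Z^{-2}$.
\item If $r\gg Z^{-2}$, then $O(Z^{2\delta}r^\delta)$ words of norm $\asymp Z$ satisfy $\angle(\gamma\hat z,L)\ll r$.
\item If $r\gg\kappa^m$, then $\sum\|\gamma\|^{-2\delta}\ll r^\delta$, where the sum is over the words of length $m$ with $\angle(\gamma\hat z,L)\ll r$.
\end{enumerate}
Statements (2)--(4) also hold with $\gamma^{\mathsf T}e_2$ in place of $\gamma\hat z$.
\end{lemma}

\begin{proof}
The vector $\gamma\hat z$ is proportional to $\alpha\widehat{\beta z}$, and $|\det(\alpha\widehat{\beta z},\alpha\hat z')|=|\beta z-z'|\ll1$. Also $|\det(\gamma^{\mathsf T}e_2,\beta^{\mathsf T}e_2)|\le\|\alpha\|$. This proves (1).

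In (2), the bound $|\det(\gamma e_i,\gamma\hat z)|\ll1$ shows that both columns of $\gamma$ lie within $O(1/Z)$ of the line $L$. If $\gamma'$ is another such word, a column of $\gamma$ and a column of $\gamma'$ therefore have bounded determinant. Thus $\gamma^{-1}\gamma'$ is a bounded integral matrix.

For (3) and (4) we may assume $r\le1$. Split off a prefix of norm $\asymp r^{-1/2}$. By (1) and (2) it has $O(1)$ possibilities, and \eqref{eq:count} applies to the other factor. For $\gamma^{\mathsf T}e_2$, use rows and suffixes.
\end{proof}

We also fix a unimodular $w\in\OO^2$ with $z_0=w_1/w_2\in D$, and put
\[
d(\gamma)=e_2\cdot\gamma w=w_2\,j(\gamma,z_0),\qquad r(n)=\#\{\gamma\in\Sigma:d(\gamma)=n\}.
\]
Then $|d(\gamma)|\asymp\|\gamma\|$. \emph{Until the end of Section \ref{sec:convert} we assume $\delta>3/2$.}

\subsection{Continued fractions setting}
This is the case $\OO=\Z[i]$, $\G=\{g_a:a\in\A\}$, $D=\{|z-\frac12|\le\frac12\}$ and $w=e_2$, where $\A-\A$ generates $\Z[i]$. Here $r=r_\A$.

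The disks $D+a$ have disjoint interiors and lie in $\{\operatorname{Re}z\ge1\}$, which $1/z$ maps into $D$. This gives condition (1). Since the $g_a$ are symmetric, the bottom row $(c,d)$ of any word has $c/d\in D$. As $1+zz'\ne0$ on $D\times D$, we get $|j(\gamma,z)|\asymp|c|+|d|$ on $D$. The top row is $O(|c|+|d|)$ because $\gamma D\subset D$. This gives condition (2).

Put $l_x=\left(\begin{smallmatrix}1&0\\x&1\end{smallmatrix}\right)$. Then
\begin{equation}\label{eq:gen}
g_ag_b^{-1}=l_{a-b},\qquad g_c\,g_ag_b^{-1}g_c^{-1}=l_c\,l_{a-b}^{\mathsf T}\,l_c^{-1}.
\end{equation}
Since $\Z[i]$ is Euclidean, the quotients $\tau'\tau^{-1}$ of words of length two generate $\SL_2(\Z[i])$.

\begin{lemma}\label{lem:50}
The alphabet $\A=\{a\in\N+i\Z:|a|\le50\}$ has $\delta>3/2$.
\end{lemma}

\begin{proof}
It suffices to show that $\sum_{a\in\A}|z+a|^{-3}>1$ on $D$. Comparison with an integral gives
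\[
\sum_{k\in\Z}(x^2+(k+y)^2)^{-3/2}\ge2x^{-2}-x^{-3},
\]
and the right side decreases for $x\ge1$. Since $0\le\operatorname{Re}z\le1$, the sum over all of $\N+i\Z$ is at least $\sum_{x=2}^\infty(2x^{-2}-x^{-3})=2\zeta(2)-\zeta(3)-1>1.087$. Comparing each term with the unit square centered at $a$, the terms with $|a|>50$ contribute at most $\pi\int_{49}^\infty t(t-2)^{-3}\,dt<0.069$.
\end{proof}

\subsection{Local densities}
Let $\Omega$ be the closure of $\Sigma$ in $\GL_2(\widehat\OO)$. It is a compact group. Let $m_\Omega$ be its Haar probability measure and $\Omega_q$ its reduction modulo $q\in\N$.

The limit set has dimension greater than $1$, so it lies on no circle. Therefore $\langle\G\rangle\cap\SL_2(\OO)$ is Zariski dense in $\SL_2(\C)$ viewed as a real group (see \cite[Section 7]{Sar}). Strong approximation \cite{Wei,Nor} says that a finitely generated Zariski dense subgroup of $\mathbf G(\Z)$, with $\mathbf G$ connected, simply connected and semisimple, has open closure in $\mathbf G(\widehat\Z)$. Applied to $\operatorname{Res}_{\K/\mathbb Q}\SL_2$, it gives $q_0\in\N$ with
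\[
\Omega\supset\{g\in\SL_2(\widehat\OO):g\equiv1\bmod q_0\}.
\]
In the continued fractions setting we take $q_0=1$, by \eqref{eq:gen}. For $\rho\in\K/\OO$ and $n\in\OO\setminus\{0\}$ define
\begin{gather*}
G(\rho)=\int_\Omega e(\rho\,d(g))\,dm_\Omega(g),\qquad \fS_H(n)=\sum_{N\fq(\rho)\le H^2}G(\rho)e(-\rho n),\\
\fS(n)=q_0^2\,m_\Omega\{g:d(g)\equiv n\bmod q_0\}\prod_{\fp\nmid q_0}\frac{1-1_{\fp\mid n}N\fp^{-1}}{1-N\fp^{-2}}.
\end{gather*}
In the continued fractions setting this is the function $\fS$ of Theorem \ref{thm:CF}.

\begin{lemma}\label{lem:local}
The set $d(\Omega)\subset\widehat\OO$ is a union of classes modulo $q_0$. For nonzero $n\in\OO\cap d(\Omega)$ we have $\fS(n)\gg\prod_{\fp\mid n}(1-N\fp^{-1})$. Moreover,
\[
\sum_{0<|n|\le R}|\fS(n)-\fS_H(n)|^2\ll R^2H^{-2}.
\]
\end{lemma}

\begin{proof}
The principal congruence subgroup of level $q_0$ is transitive on the unimodular vectors of $\widehat\OO^2$ in a given class modulo $q_0$. So $gw$ is uniformly distributed on the unimodular vectors that reduce into $\Omega_{q_0}w$. The first two claims follow.

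It also follows that $G(\rho_0+\rho_1)=G(\rho_0)G(\rho_1)$ when $\fq(\rho_0)$ divides a power of $q_0$ and $\fq(\rho_1)$ is coprime to $q_0$. Here $G(\rho_0)=0$ unless $\fq(\rho_0)\mid q_0$. Also $G(\rho_1)=\prod_{\fp\mid\fq(\rho_1)}(1-N\fp^2)^{-1}$ if $\fq(\rho_1)$ is square-free, and $G(\rho_1)=0$ otherwise. Evaluating the Ramanujan sums, we find that $\fS_H(n)\to\fS(n)$ and that the $\rho$ with denominator $\fq$ contribute $O(N\fq^{-2}N(\fq+n\OO))$. Hence
\[
|\fS(n)-\fS_H(n)|\ll\sum_{\fd\mid n}N\fd^{-1}\min(1,N\fd/H^2)\le H^{-1}\sum_{\fd\mid n}N\fd^{-1/2}.
\]
The last divisor sum has bounded mean square, because $\sum_{\fd,\fd'}(N\fd\,N\fd')^{-1/2}N(\fd\cap\fd')^{-1}$ converges.
\end{proof}

\section{Congruence transfer operators and their spectral bounds}\label{sec:transfer}
The goal of this section is the following count. It is uniform in all moduli in the continued fractions setting.

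\begin{proposition}\label{prop:count}
There is $c>0$ with the following property. For each $q\in\N$ there is $\eta>0$ such that, for $x\in\Omega_q$ and smooth $\Phi$ supported in a fixed compact subset of $\C^\times$,
\[
\sum_{\substack{\gamma\in\Sigma\\ \gamma\equiv x\bmod q}}\Phi\Bigl(\frac{d(\gamma)}R\Bigr)=\frac{cR^{2\delta}}{\#\Omega_q}\int_\C\Phi(y)|y|^{2\delta-2}\,dy+O_q\bigl(\|\Phi\|_{C^5}R^{2\delta-\eta}\bigr).
\]
In the continued fractions setting, $\eta$ and the implied constant are independent of $q$.
\end{proposition}

For $s\in\C$ and $k\in\Z$ put
\[
\chi(y)=|y|^{-2s}(y/|y|)^k,\qquad \sigma=\operatorname{Re}s,\qquad T=1+|\operatorname{Im}s|+|k|.
\]
Let $\varpi$ be a unitary representation of some $\Omega_q$ on a finite-dimensional space $E$. On Lipschitz functions $f:D\to E$ define $\M f(z)=\sum_{g\in\G}\chi(j(g,z))\varpi(g)^{-1}f(gz)$. Then
\[
\M^mf(z)=\sum_{\len\gamma=m}\chi(j(\gamma,z))\varpi(\gamma)^{-1}f(\gamma z).
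\]
On $D$ we have $\partial_z\log j(\gamma,z)=O(1)$ and $|\gamma'(z)|\ll\kappa^{\len\gamma}$. So for $|\sigma-\delta|\le\epsilon\le\frac12$, uniformly in $\varpi$,
\begin{equation}\label{eq:LY}
\begin{aligned}
\|\M^mf\|_\infty&\ll e^{O(\epsilon m)}\|f\|_\infty,\\
\Lip(\M^mf)&\ll e^{O(\epsilon m)}\bigl(T\|f\|_\infty+\kappa^m\Lip f\bigr).
\end{aligned}
\end{equation}

\subsection{Large frequencies}
\begin{lemma}\label{lem:large}
There exist $\epsilon,T_0>0$ such that if $|\sigma-\delta|\le\epsilon$ and $T\ge T_0$, then for every $\varpi$ the spectral radius of $\M$ is less than $1$. Moreover, $\|(1-\M)^{-1}f\|_\infty\ll T|f|$ for constant functions $f$.
\end{lemma}

\begin{proof}
Use the norm $\|f\|_\infty+T^{-1}\Lip f$, and let $f$ have norm at most $1$. Let $m\asymp\log T$ be least with $\kappa^m\le T^{-2}$. Fix $z\in D$, and write each word of length $3m$ as $\gamma=\alpha\beta_1\beta_2$ with factors of length $m$. Then $f(\gamma z)=f(\alpha z)+O(T^{-1})$, and
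\[
j(\gamma,z)=j(\alpha\beta_1,z)\,j(\beta_2,z)\,(1+ab).
\]
Here $b=\beta_2z-z$, and $a$ is the lower left entry of $\alpha\beta_1$ divided by $j(\alpha\beta_1,z)$. The numbers $a$ are bounded, and $|1+ab|\asymp1$ for all $b$ in a fixed neighborhood of $D-z$. We obtain
\begin{equation}\label{eq:bilinear}
|\M^{3m}f(z)|\ll T^{O(\epsilon)}\Bigl(T^{-1}+\sum_{\alpha}\|\alpha\|^{-2\delta}\sum_{\beta_2}\|\beta_2\|^{-2\delta}|U_\alpha(b)|\Bigr),
\end{equation}
where $U_\alpha(b)=\sum_{\beta_1}\chi(1+ab)\,y_{\alpha,\beta_1}$ for certain vectors with $|y_{\alpha,\beta_1}|\le\|\beta_1\|^{-2\delta}$.

Fix $\alpha$ and write $U=U_\alpha$. The distance between two values of $a$ is comparable to the angle between the corresponding bottom rows. So Lemma \ref{lem:sep}(1) and (4) show that the points $a$, weighted by $\|\beta_1\|^{-2\delta}$, give mass $O(r^\delta)$ to any disk of radius $r\ge1/T$. The same is true of the points $b$, weighted by $\|\beta_2\|^{-2\delta}$. The Sobolev inequality on disks of radius $1/T$ now gives
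\[
\sum_{\beta_2}\|\beta_2\|^{-2\delta}|U(b)|^2\ll T^{2-\delta}\sum_{|\mu|\le2}\int\psi(b)\,\bigl|T^{-|\mu|}\partial^\mu U(b)\bigr|^2\,db,
\]
where $\psi$ is a smooth cutoff to the neighborhood above.

Expand the square. The term indexed by $a,a'$ is an oscillatory integral whose amplitude has bounded derivatives. Its phase is locally $\operatorname{Re}\bigl(\omega\log\frac{1+ab}{1+a'b}\bigr)$, where $\omega=-2\operatorname{Im}s-ik$ has modulus $\asymp T$. We have
\[
\partial_b\log\frac{1+ab}{1+a'b}=\frac{a-a'}{(1+ab)(1+a'b)},
\]
and all higher derivatives are $O(|a-a'|)$. Integration by parts bounds the integral by $O((1+T|a-a'|)^{-3})$. The weighted sum of this over $a,a'$ is $O(T^{-\delta})$. By Cauchy--Schwarz, the sum over $\beta_2$ in \eqref{eq:bilinear} is $O(T^{1-\delta})$.

For small $\epsilon$ we conclude that $\|\M^{3m}f\|_\infty\ll T^{-1/3}$. Applying \eqref{eq:LY} for $m$ further steps shows that $\M^{4m}$ has norm at most $\frac12$, once $\epsilon$ is small and $T$ is large. The Neumann series and \eqref{eq:LY} bound the resolvent by $O(mT^{O(\epsilon)})\ll T$.
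\end{proof}

\subsection{Small frequencies}
When $\sigma=\delta$, put $Mf=h^{-1}\M(hf)$. Then $M^mf(z)$ is a convex combination, with positive weights, of the vectors
\begin{equation}\label{eq:convex}
y_\gamma=\frac{\chi(j(\gamma,z))}{|\chi(j(\gamma,z))|}\,\varpi(\gamma)^{-1}f(\gamma z),\qquad\len\gamma=m.
\end{equation}

\begin{lemma}\label{lem:aperiodic}
Let $\sigma=\delta$ and let $\varpi$ be irreducible. Then $1-\M$ is invertible unless $s=\delta$, $k=0$ and $\varpi$ is trivial.
\end{lemma}

\begin{proof}
By \eqref{eq:LY} and Hennion's theorem \cite{Hen}, the essential spectral radius is at most $\kappa$. So if $1-\M$ is not invertible, then $Mf=f$ for some $f\ne0$. Choose $z$ where $|f|$ is maximal. By strict convexity, $y_\gamma=f(z)$ for every word $\gamma$.

Take $l$th tensor powers of this identity. It shows that the operator with parameters $(\delta+il\operatorname{Im}s,\,lk,\,\varpi^{\otimes l})$ has powers that do not tend to zero. For large $l$ this contradicts Lemma \ref{lem:large}, unless $\operatorname{Im}s=k=0$. In that case $f(\gamma z)=\varpi(\gamma)f(z)$. For $g\in\G$ we get $|\varpi(g)f(z)-f(z)|=|f(\alpha gz)-f(\alpha z)|$, which tends to $0$ as $\len\alpha\to\infty$. Thus $\varpi$ is trivial.
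\end{proof}

We recall property $(\tau)$ for $\SL_2(\Z[i])$ \cite{Clo}. For each finite generating set $S$ there is $C_S$ with the following property. In any unitary representation of a congruence quotient, every vector $y$ lies within $C_S\max_{g\in S}|gy-y|$ of the invariant vectors.

\begin{lemma}\label{lem:small}
In the continued fractions setting there is $\epsilon>0$ with the following property. For all but finitely many irreducible representations $\varpi$ of $\Omega$, the operators $(1-\M)^{-1}$ exist and are uniformly bounded for $|\sigma-\delta|\le\epsilon$ and $T\le T_0$.
\end{lemma}

\begin{proof}
The group $\SL_2(\Z[i])$ has finite abelianization. Indeed, it is generated by finitely many elementary matrices, each conjugate to its inverse by $\operatorname{diag}(i,-i)$. Its closure has index two in $\Omega$. We may therefore assume that $\varpi$ has no line invariant under $\SL_2(\Z[i])$.

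Let $\sigma=\delta$, and use the norm $\max(\|f\|_\infty,\Lip f/A)$. By \eqref{eq:LY} we can fix $A$ so that $\Lip(M^mf)\le A/2$ for all large $m$ and all $f$ of norm at most $1$. We claim that $\|M^mf\|_\infty\le1-\epsilon_1$ for suitable $m$ and $\epsilon_1>0$ independent of $\varpi$.

Suppose that $|M^mf(z)|>1-\epsilon_1$. The weights in \eqref{eq:convex} are bounded below in terms of $m$. Hence every $y_\gamma$ lies within $O_m(\epsilon_1^{1/2})$ of $M^mf(z)$. Fix a word $\alpha$ of length $m-2$ and put $y=\varpi(\alpha)^{-1}f(\alpha z)$. For $\len\tau=2$, the vector $y_{\alpha\tau}$ equals $\varpi(\tau)^{-1}y+O(\kappa^m)$ up to a scalar of modulus one.

Choose $m$ large and then $\epsilon_1$ small. Then $|y|\ge\frac12$, and $y$ is as close as we wish to being an eigenvector of every $\varpi(\tau'\tau^{-1})$ with $\len\tau=\len\tau'=2$. By \eqref{eq:gen}, the orthogonal projection $P$ onto $\C y$ is then almost invariant under a fixed generating set of $\SL_2(\Z[i])$, in the Hilbert--Schmidt norm. By property $(\tau)$, the average of the conjugates of $P$ lies within $\frac14$ of $P$. This average is self-adjoint and commutes with $\varpi(\SL_2(\Z[i]))$. It has exactly one eigenvalue above $\frac12$, which is simple. This gives an invariant line, a contradiction.

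So $M^m$ has norm at most $1-\epsilon_1$, with $\epsilon_1\le\frac12$. As $m$ is fixed, the bound $1-\epsilon_1/2$ persists for $\sigma$ near $\delta$, uniformly in $\varpi$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
For $\sigma>\delta$ and $y\in E$, viewed as a constant function,
\[
\sum_{\gamma\in\Sigma}\chi(j(\gamma,z_0))\varpi(\gamma)^{-1}y=\bigl((1-\M)^{-1}y\bigr)(z_0).
\]
Let $\varpi$ be irreducible. By Lemmas \ref{lem:large} and \ref{lem:aperiodic} and compactness, this function continues to a strip $|\sigma-\delta|\le\epsilon$, with $\epsilon$ independent of $k$, and is $O(T|y|)$ there. The only exception is a simple pole at $s=\delta$ when $k=0$ and $\varpi$ is trivial. Its residue is positive by the Ruelle--Perron--Frobenius theorem. In the continued fractions setting, Lemma \ref{lem:small} makes $\epsilon$ and the implied constant independent of $\varpi$.

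The indicator of $\gamma\equiv x$ is a matrix coefficient between unit vectors of the regular representation of $\Omega_q$. The trivial representation contributes $1/\#\Omega_q$ to it. Now expand $\Phi$ in the characters $\chi$ of $\C^\times$ by Mellin inversion. The coefficients are $O(\|\Phi\|_{C^5}T^{-5})$. Moving the contour to $\sigma=\delta-\epsilon$ proves the proposition.
\end{proof}

\section{Non-divergence of congruence lattices}\label{sec:lattices}
In this section $Q\ge1$, and $\fq$ is an ideal with $Q^2\le N\fq<4Q^2$. All estimates are uniform in $\fq$. For unimodular $v$ define
\[
\Lambda(v)=\{z\in\OO^2:\det(z,v)\in\fq\},\qquad \ell(v)=\min\{|z|:z\in\Lambda(v),\ z\ne0\}.
\]
We have $\Lambda(\gamma v)=\gamma\Lambda(v)$. The identity $\det(z,z')v=\det(v,z')z+\det(z,v)z'$ shows that $\det(z,z')\in\fq$ for all $z,z'\in\Lambda(v)$.

\begin{lemma}\label{lem:lines}
The vectors of $\Lambda(v)$ of norm $O(Q^{1/2})$ lie on $O(1)$ complex lines. Their number is $O(1+Q/\ell(v)^2)$.
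\end{lemma}

\begin{proof}
Cover $\mathbb P^1(\C)$ by $O(1)$ sufficiently small disks. Two such vectors with directions in the same disk have determinant of modulus less than $Q$. It lies in $\fq$, so it vanishes. On each line the vectors are $\ell(v)$-separated.
\end{proof}

\begin{proposition}\label{prop:nondiv}
Let $X\gg Q^{1/2}$ and $Z\ge1$. The number of words $\gamma$ with $\|\gamma\|\asymp X$ and $\ell(\gamma w)\le Q^{1/2}/Z$ is $O(X^{2\delta}Z^{-2\delta})$.
\end{proposition}

\begin{proof}
By \eqref{eq:count} we may assume that $Z$ is large. Let $\gamma$ be such a word, and choose a nonzero $z\in\Lambda(\gamma w)$ with $|z|\le Q^{1/2}/Z$.

We first show that $|\gamma^{-1}z|\ge Q^{1/2}/|w|$. Otherwise $\det(\gamma^{-1}z,w)$ is an element of $\fq$ of modulus less than $Q$, hence zero. Then $\gamma^{-1}z$ is a nonzero integral multiple of $w$. This gives $|z|\ge|\gamma w|\asymp X\gg Q^{1/2}$, which is impossible for large $Z$.

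Let $\alpha$ be the shortest prefix of $\gamma$ with $|\alpha^{-1}z|\ge Q^{1/2}/|w|$. It is nonempty because $Z$ is large. Write $\gamma=\alpha\beta$ and $y=\alpha^{-1}z$. Then
\[
y\in\Lambda(\beta w),\qquad |y|\asymp Q^{1/2},\qquad \|\alpha\|\ge|y|/|z|\gg Z.
\]
We count the words for which $\|\alpha\|\in[W,2W)$, where $W\gg Z$ is a power of two. There are $O((X/W)^{2\delta})$ choices of $\beta$. Given $\beta$, Lemma \ref{lem:lines} leaves $O(1)$ choices for the line $\C y$. Finally,
\[
|\alpha^{\mathsf T}e_2\cdot y|\le|z|\ll|y|/Z,
\]
so $\alpha^{\mathsf T}e_2$ makes an angle $O(1/(WZ))$ with $(y_2,-y_1)$. Since $1/(WZ)\gg W^{-2}$, Lemma \ref{lem:sep}(3) leaves $O(W^{2\delta}(WZ)^{-\delta})$ choices of $\alpha$. The total is $\ll X^{2\delta}\sum_{W\gg Z}(WZ)^{-\delta}\ll X^{2\delta}Z^{-2\delta}$.
\end{proof}

Given a constant $C_1$ and $x\in\K^2$, define the cluster size
\[
\lambda(x)=\#\{x'\in\K^2:\ N\fq(x')<4Q^2,\ |x'-x|\le2C_1Q^{-3/2}\}.
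\]
It depends only on $x$ modulo $\OO^2$.

\begin{corollary}\label{cor:cluster}
If $\rho\in\K$ has denominator $\fq$ and $X\gg Q^{1/2}$, then
\[
\sum_{\|\gamma\|\asymp X}\lambda(\rho\gamma w)\ll X^{2\delta}.
\]
\end{corollary}

\begin{proof}
Put $v=\gamma w$ and $x=\rho v$. Since $v$ is unimodular, $\fq(x)=\fq$. Fix a nonzero $q\in\fq$ with $|q|\ll Q$. For each $x'$ counted by $\lambda(x)$, choose a nonzero $q'\in\fq(x')$ with $|q'|\ll Q$, and put $z=qq'(x'-x)$. Then
\[
z\in\OO^2,\qquad |z|\ll Q^{1/2},\qquad \det(z,v)=q\det(q'x',v)\in\fq.
\]
The congruence $q'x\equiv-z/q\bmod\OO^2$ shows that $z$ determines $q'$ modulo $\fq$. This leaves $O(1)$ possibilities for $q'$, and the pair $(z,q')$ determines $x'$. So Lemma \ref{lem:lines} gives $\lambda(x)\ll1+Q/\ell(v)^2$. By Proposition \ref{prop:nondiv}, the sum is $\ll X^{2\delta}\sum_{i\ge0}2^{i(2-2\delta)}\ll X^{2\delta}$.
\end{proof}

\section{The minor arc estimate}\label{sec:minor}
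Fix $\phi\in C_c^\infty(\C^\times)$ with $\phi(y)=1$ for $\frac12\le|y|\le1$. For $\theta\in\T$ put
\[
S(\theta)=\sum_{\gamma\in\Sigma}\phi(d(\gamma)/R)\,e(\theta\,d(\gamma)).
\]
For $Q,B\in\{1,2,4,\dotsc\}$ define
\[
\mathcal R_Q=\{\rho\in\K/\OO:Q^2\le N\fq(\rho)<4Q^2\},\qquad \mathcal B_B=\{t\in\C:B/2<R|t|\le B\},
\]
except that $\mathcal B_1=\{t:R|t|\le1\}$.

\begin{theorem}\label{thm:minor}
If $QB\ll R^{1/2}$, then
\[
\sum_{\rho\in\mathcal R_Q}\int_{\mathcal B_B}|S(\rho+t)|^2\,dt\ll R^{4\delta-2}\,Q^{6-4\delta}B^{4-3\delta}.
\]
\end{theorem}

\begin{proof}
Put $Y=Q^{3/2}B$ and $X=R/Y$. The hypothesis gives $X\gg Q^{1/2}B$.

\medskip\noindent\emph{Step 1: cutting the words.}
Fix a small constant $c_1>0$. Let $\mathcal W$ be the set of words of norm at least $c_1Y$ all of whose proper prefixes have norm less than $c_1Y$. This set is prefix-free, and its elements have norm $\asymp Y$. Every word contributing to $S$ has a unique factorization $\alpha\beta$ with $\alpha\in\mathcal W$, and then $\|\beta\|\asymp X$. Let $\mathcal V$ be the set of all words whose norm lies in this range. Write $x_\alpha=\alpha^{\mathsf T}e_2$ and $v_\beta=\beta w$. Then
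\[
S(\theta)=\sum_{\beta\in\mathcal V}F_\beta(\theta v_\beta),\qquad F_\beta(\xi)=\sum_{\alpha\in\mathcal W}\phi(x_\alpha\cdot v_\beta/R)\,e(x_\alpha\cdot\xi)\quad(\xi\in\T^2).
\]
Put $F(\xi)=\sum_{\alpha\in\mathcal W}e(x_\alpha\cdot\xi)$. By Lemma \ref{lem:sep}(2), the map $\alpha\mapsto x_\alpha$ has bounded fibers. Hence
\begin{equation}\label{eq:parseval}
\int_{\T^2}|F|^2\ll Y^{2\delta}.
\end{equation}
Let $\psi\in C_c^\infty(\C^2)$ be a fixed function equal to $1$ at all the points $x_\alpha/Y$. The functions $y\mapsto\psi(y)\phi(y\cdot v_\beta/X)$ form a bounded family in $C_c^\infty(\C^2)$. Fourier inversion and Cauchy--Schwarz give
\begin{equation}\label{eq:local}
|F_\beta(\xi)|^2\ll\int_{\C^2}(1+|y|)^{-5}\,|F(\xi+y/Y)|^2\,dy.
\end{equation}

\medskip\noindent\emph{Step 2: reduction to an overlap count.}
Choose $C_1$ so that $1/Y+|tv_\beta|\le C_1Q^{-3/2}$ for all $t\in\mathcal B_B$ and $\beta\in\mathcal V$. This is possible since $BX/R=Q^{-3/2}$. Define $\lambda$ with this constant. For $\rho\in\mathcal R_Q$ we have $\lambda(\rho v_\beta)\ge1$, and Cauchy--Schwarz and Corollary \ref{cor:cluster} give
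\[
|S(\rho+t)|^2\ll X^{2\delta}\sum_{\beta\in\mathcal V}\frac{|F_\beta((\rho+t)v_\beta)|^2}{\lambda(\rho v_\beta)}.
\]
Insert \eqref{eq:local}, cover the $y$-space by unit balls, and change variables in each ball. By \eqref{eq:parseval}, the quantity to be estimated is
\begin{equation}\label{eq:reduce}
\ll X^{2\delta}\cdot Y^4\cdot Y^{2\delta}\cdot\sup_{\xi\in\C^2}\mathsf m(\xi),
\end{equation}
where
\[
\mathsf m(\xi)=\sum_{\rho\in\mathcal R_Q}\sum_{\beta\in\mathcal V}\frac{\operatorname{meas}\{t\in\mathcal B_B:\operatorname{dist}((\rho+t)v_\beta-\xi,\OO^2)\le1/Y\}}{\lambda(\rho v_\beta)}.
\]

\medskip\noindent\emph{Step 3: the overlap count.}
Fix $\xi$. Let $\mathcal X$ be the set of $x\in\K^2$ with $Q^2\le N\fq(x)<4Q^2$ and $|x-\xi|\le C_1Q^{-3/2}$. Each $x\in\mathcal X$ has $\lambda(x)\ge\#\mathcal X$, so
\begin{equation}\label{eq:weights}
\sum_{x\in\mathcal X}\lambda(x)^{-1}\le1.
\end{equation}
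If $(\rho,\beta,t)$ contributes to $\mathsf m(\xi)$, then there is $x\in\mathcal X$ with
\begin{equation}\label{eq:incidence}
x\equiv\rho v_\beta\bmod\OO^2,\qquad |tv_\beta-(\xi-x)|\le1/Y.
\end{equation}
Fix $x$ and put $\fq=\fq(x)$. Given $\beta$, the first condition determines $\rho$, because $v_\beta$ is unimodular. The second confines $t$ to a set of measure $O((XY)^{-2})=O(R^{-2})$.

It remains to count the words $\beta$ for which \eqref{eq:incidence} is solvable. If $B\ge2$, then $|tv_\beta|\asymp B/Y$. So in all cases $v_\beta$ makes an angle $O(1/B)$ with a line depending only on $\xi-x$. Also $\fq(\rho)=\fq$. If $\rho v_\beta\equiv\rho'v_{\beta'}\bmod\OO^2$, taking the determinant with $v_{\beta'}$ gives $\det(v_\beta,v_{\beta'})\in\fq$. Thus all these vectors $v_\beta$ lie in a single lattice $\Lambda(v)$.

Factor $\beta=\beta_1\beta_2\beta_3$ with
\[
\|\beta_1\|\asymp B^{1/2},\qquad\|\beta_2\|\asymp X(BQ)^{-1/2},\qquad\|\beta_3\|\asymp Q^{1/2}.
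\]
By Lemma \ref{lem:sep}(1) and (2), there are $O(1)$ choices of $\beta_1$. By \eqref{eq:count}, there are $O(X^{2\delta}(BQ)^{-\delta})$ choices of $\beta_2$. Given these, $\beta_3w$ is a vector of norm $O(Q^{1/2})$ in $\Lambda((\beta_1\beta_2)^{-1}v)$. Lemmas \ref{lem:lines} and \ref{lem:sep}(2) then leave $O(1)$ choices of $\beta_3$.

Together with \eqref{eq:weights}, this gives $\mathsf m(\xi)\ll R^{-2}X^{2\delta}(BQ)^{-\delta}$. So \eqref{eq:reduce} is
\[
\ll R^{4\delta-2}\,Y^{4-2\delta}(BQ)^{-\delta}=R^{4\delta-2}\,Q^{6-4\delta}B^{4-3\delta}.\qedhere
\]
\end{proof}

\section{Converting the estimates to a count with fixed denominator}\label{sec:convert}
\begin{theorem}\label{thm:variance}
For every ping-pong system with $\delta>3/2$, and $c$ as in Proposition \ref{prop:count},
\[
\sum_{R/2<|n|\le R}\Bigl|r(n)-c\,\fS(n)|n|^{2\delta-2}\Bigr|^2=o(R^{4\delta-2}).
\]
In the continued fractions setting the sum is $O(R^{4\delta-2-\eta})$ for some $\eta>0$.
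\end{theorem}

\begin{proof}
Let $2\le H\le R^{1/10}$. Let $\mathfrak M\subset\T$ be the union of the disks $\{\rho+t:|t|\le H/R\}$ over all $\rho$ with $N\fq(\rho)\le H^2$. There are $O(H^4)$ centers, and they are $H^{-2}$-separated, so the disks are disjoint. Put $r_{\mathfrak M}(n)=\int_{\mathfrak M}S(\theta)e(-\theta n)\,d\theta$.

By Dirichlet's box principle, for each $\theta$ there is a nonzero $q\in\OO$ with $|q|\ll R^{1/2}$ and $\operatorname{dist}(q\theta,\OO)\le R^{-1/2}$. Hence $\theta\in\mathcal R_Q+\mathcal B_B$ for some $Q,B$ with $QB\ll R^{1/2}$. If $\theta\notin\mathfrak M$, then also $\max(2Q,B)>H$. Since $3/2<\delta\le2$, we have $4-3\delta\le6-4\delta<0$. Parseval's identity and Theorem \ref{thm:minor} give
\begin{equation}\label{eq:minor}
\sum_{n\in\OO}|\phi(n/R)r(n)-r_{\mathfrak M}(n)|^2=\int_{\T\setminus\mathfrak M}|S|^2\ll R^{4\delta-2}H^{6-4\delta}.
\end{equation}

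On $\mathfrak M$ we apply Proposition \ref{prop:count} with $q=N\fq(\rho)\le H^2$ and $\Phi(y)=\phi(y)e(Rty)$. We have $\#\Omega_q\le H^{16}$ and $\|\Phi\|_{C^5}\ll H^5$. Therefore
\[
S(\rho+t)=cR^{2\delta}G(\rho)\int_\C\phi(y)|y|^{2\delta-2}e(Rty)\,dy+O^*(H^{21}R^{2\delta-\eta}).
\]
The star means that $\eta$ and the implied constant may depend on $H$, except in the continued fractions setting. The integral decays rapidly in $R|t|$, and $\fS_H\ll H^4$. So for $R/2<|n|\le R$, Fourier inversion gives
\[
r_{\mathfrak M}(n)=c\,\fS_H(n)|n|^{2\delta-2}+O(H^{-1}R^{2\delta-2})+O^*(H^{27}R^{2\delta-2-\eta}).
\]
Combine this with \eqref{eq:minor} and Lemma \ref{lem:local}. As $H^{-2}\le H^{6-4\delta}$, the sum in the theorem is
\[
O(R^{4\delta-2}H^{6-4\delta})+O^*(R^{4\delta-2}H^{54}R^{-2\eta}).
\]
In general, let $R\to\infty$ and then $H\to\infty$. In the continued fractions setting, take $H$ to be a small power of $R$.
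\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:CF} and Corollary \ref{cor:CF}]
Theorem \ref{thm:CF} follows by summing over dyadic annuli. The alphabet in Corollary \ref{cor:CF} contains $1$, $2$ and $1+i$, so it satisfies the hypotheses by Lemma \ref{lem:50}.

For part (1), discard the $n$ with $|n|\le R^{1-\epsilon}$, for a small $\epsilon>0$. Then apply Chebyshev's inequality, using $\fS(n)\gg_\epsilon|n|^{-\epsilon}$. For part (2), Cauchy--Schwarz allows us to replace $r_\A(n)$ by its main term at a total cost $O(R^{2\delta-\eta/2})$. There are asymptotically $2R^2/\log R$ Gaussian primes of modulus at most $R$, and partial summation finishes the proof.
\end{proof}

\section{Arbitrary semigroups}\label{sec:general}
We reduce Theorem \ref{thm:general} to Theorem \ref{thm:variance}. The first step is a version of the argument of Bishop--Jones \cite{BJ}. We identify nonzero vectors with their directions in $\mathbb P^1(\C)$.

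\begin{lemma}\label{lem:extract}
Let $\Gamma$ and $w$ be as in Theorem \ref{thm:general}. There exist a finite set $\G\subset\Gamma$, an element $\gamma_1\in\Gamma$, and closed round disks $D\subset\operatorname{int}D'$ in $\mathbb P^1(\C)$ with the following properties. The disks $gD'$, $g\in\G$, are disjoint and lie in $D$. We have $\gamma_1w\in D$. The monoid $\Sigma$ generated by $\G$ has critical exponent greater than $3/2$.
\end{lemma}

\begin{proof}
Fix $\delta'\in(3/2,\delta_\Gamma)$. For arbitrarily large $Z$, at least $Z^{2\delta'}$ elements of $\Gamma$ have norm in $[Z,2Z)$. For such an element $\gamma$, let $\gamma^-$ be its most contracted direction and $\gamma^+$ the image of its most expanded direction. Pass to a sequence of $Z$ along which the distribution of $(\gamma^+,\gamma^-)$ converges, and choose $(x^+,x^-)$ in the support of the limit.

A discrete group fixing a point of $\mathbb P^1(\C)$ has critical exponent at most $1$, so $\Gamma$ fixes no point. Hence there are $\gamma',\gamma''\in\Gamma\cup\{1\}$ with $\gamma'x^+\ne x^-$ and $\gamma''w\ne x^-$. Choose $D$ and $D'$ centered at $\gamma'x^+$, with $x^-\notin D'$.

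For large $Z$ in the sequence, $\gg Z^{2\delta'}$ of our elements have $(\gamma^+,\gamma^-)$ in a fixed small neighborhood of $(x^+,x^-)$. For each of them, $\gamma'\gamma$ maps $D'\cup\{\gamma''w\}$ into $D$, within distance $O(Z^{-2})$ of $\gamma'\gamma^+$. The proof of Lemma \ref{lem:sep}(2) shows that a disk of radius $Z^{-2}$ contains $\gamma^+$ for only $O(1)$ of these elements. We can therefore select a set $\G$ of $\gg Z^{2\delta'}$ elements $g=\gamma'\gamma$ for which the disks $gD'$ are disjoint.

The monoid $\Sigma$ is then free, with generators of norm $O(Z)$. Its critical exponent is at least $\delta'-O(1/\log Z)$, which exceeds $3/2$ for large $Z$. Finally, take $\gamma_1=g\gamma''$ for any $g\in\G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
Take the data of Lemma \ref{lem:extract}. Call a unimodular vector $u'$ \emph{transverse} if $u'\cdot x\ne0$ for all $x\in D'$. For any unimodular $u'$, some $g^{\mathsf T}u'$ with $g\in\G$ is transverse, because the disks $gD'$ are disjoint.

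Let $u'$ be transverse and let $g_0\in\SL_2(\OO)$ have bottom row $u'$. Then $g_0D'\subset\C$, and we claim that $(g_0\G g_0^{-1},g_0D)$ is a ping-pong system. Condition (1) is clear. Each word $\gamma$ of this system preserves the bounded disk $g_0D'$. So $j(\gamma,\cdot)$ has no zero there, and on $g_0D$ its modulus is comparable to the norm of the bottom row. The top row is bounded by a constant times the bottom row, since $\gamma$ is bounded on $g_0D$. This proves condition (2). By \eqref{eq:count}, the system has $\delta>3/2$. With the vector $g_0\gamma_1w$, its function $d$ takes exactly the values $u'\cdot\Sigma\gamma_1w$.

In particular, the closure $\Omega$ of $\Sigma$ is open in $\SL_2(\widehat\OO)$. The closure $\overline\Gamma$ of $\Gamma$ is a compact group containing $\Omega$. It is therefore a finite union of cosets $\gamma_0\Omega$ with $\gamma_0\in\Gamma$. Multiplying each $\gamma_0$ on the right by an element of $\G$, we may assume that $\gamma_0^{\mathsf T}u$ is transverse. By compactness, the admissible integers are the elements of $\OO$ lying in
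\[
u\cdot\overline\Gamma w=u\cdot\overline\Gamma\gamma_1w=\bigcup_{\gamma_0}u\cdot\gamma_0\Omega\gamma_1w.
\]
By Lemma \ref{lem:local}, this is a union of residue classes.

Fix $\gamma_0$ and $\epsilon>0$, and consider the $n\in u\cdot\gamma_0\Omega\gamma_1w$ with $\prod_{\fp\mid n}(1-N\fp^{-1})\ge\epsilon$. By Lemma \ref{lem:local} and Theorem \ref{thm:variance}, all but $o(R^2)$ of those with $|n|\le R$ lie in $u\cdot\gamma_0\Sigma\gamma_1w\subset u\cdot\Gamma w$. The function $\prod_{\fp\mid n}(1-N\fp^{-1})^{-1}$ has bounded mean, so the omitted $n$ have upper density $O(\epsilon)$. Let $\epsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:allfields}]
Apply the preceding proof to $\Gamma=\SL_2(\OO)$ and $u=w=e_2$. Here $\delta_\Gamma=2$ and every $n$ is admissible. So almost every $n$ is the second coordinate of a unimodular vector $v=(b,n)=\gamma_0\gamma\gamma_1e_2$, with $\gamma\in\Sigma$ and $\gamma_0$ in a finite set. By transversality, $|n|\asymp|v|$. We claim that
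\begin{equation}\label{eq:bad}
|p|\,|\det(p,v)|\gg|v|\qquad\text{for all $p\in\OO^2$ with $\det(p,v)\ne0$}.
\end{equation}
For $p=(x,y)$ with $|b/n-x/y|\le1$ we have $|p|\ll|y|$, so \eqref{eq:bad} gives the corollary.

Applying a fixed element of $\SL_2(\OO)$ changes only the constant in \eqref{eq:bad}. We may thus assume that $v=\gamma w$ in the notation of Section \ref{sec:prelim}. Suppose that $|p||\det(p,v)|\le\epsilon|v|$ with $\epsilon<1$. Then $1\le|p|\ll\epsilon\|\gamma\|$, so we can factor $\gamma=\alpha\beta$ with $\|\alpha\|\asymp|p|\epsilon^{-1/2}$. Orthogonal projection gives $p=\mu v+p'$ with $|\mu|\le|p|/|v|$ and $|p'|\le\epsilon/|p|$. Hence
\[
1\le|\alpha^{-1}p|\le|\mu||\beta w|+\|\alpha\||p'|\ll\frac{|p|}{\|\alpha\|}+\frac{\epsilon\|\alpha\|}{|p|}\ll\epsilon^{1/2}.
\]
So $\epsilon\gg1$, which proves \eqref{eq:bad}.
\end{proof}

\end{document}
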